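# A Chen–Zhu formula at Iwahori level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an unramified group. For every $w$ in the shrunken Weyl chambers and every $b\in B(G)$, we determine the nonemptiness, the dimension and the number of $J_b(F)$-orbits of top-dimensional components of the affine Deligne–Lusztig variety $X_w(b)$. We also show that these components have very special stabilizers. For $w=xt^\lambda$, the orbits are counted by Lakshmibai–Seshadri paths whose initial and final directions satisfy one Bruhat inequality. The main tool is a closed formula for class polynomials, valid for all $w$ and $b$.

## 1. Introduction

### 1.1 Notation

Let $G$ be an unramified reductive group over a non-archimedean local field $F$, with Frobenius $\sigma$. Let $X=X_*(T)$, let $(W,S)$ be the Weyl group, and let $\widetilde W=X\rtimes W$. The base alcove lies in the dominant chamber. Write $\Lambda=X_\sigma$ for the coinvariants and $\bar\lambda\in\Lambda$ for the image of $\lambda\in X$.

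A class $b\in B(G)$ has a Newton point $\nu_b$, a Kottwitz point $\kappa(b)$ and a defect $\operatorname{def}(b)$. We write $\lambda_b\in\Lambda$ for the best integral approximation of $\nu_b$ (see §2.1).

Let $\Sigma(w,b)$ be the set of top-dimensional irreducible components of $X_w(b)$, and let $N(w,b)=\#\,J_b(F)\backslash\Sigma(w,b)$. If $X_w(b)\ne\emptyset$, define $D(w,b)$ by
$$\dim X_w(b)=\tfrac12\big(\ell(w)+D(w,b)-\langle\nu_b,2\rho\rangle-\operatorname{def}(b)\big).$$

Write $w=xt^\lambda y$ with $x,y\in W$ and $t^\lambda y$ minimal in $Wt^\lambda y$, so that $\lambda$ is dominant. Put
$$\operatorname{depth}(\lambda)=\min_{s\in S}\langle\lambda,\alpha_s\rangle,\qquad \operatorname{dp}(w)=\min_{s\in S}\big(\langle\lambda,\alpha_s\rangle+[xs<x]-[sy<y]\big),$$
where $[\cdot]\in\{0,1\}$ is the truth value. We call $w$ *shrunken* if $\operatorname{dp}(w)\ge1$. This is the usual condition of lying in a shrunken Weyl chamber. It holds if $\operatorname{depth}(\lambda)\ge2$, and also if $y=1$ and $\lambda$ is regular. The shrunken elements $xt^\lambda$ are exactly the longest elements of the cosets in $\widetilde W/W$.

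### 1.2 Previous results

He's class polynomials compute $D$ and $N$ recursively [He14], [HNY, §3.2]. The best explicit results that I know are the following.

* For $w=w_0t^\lambda$, one has $N(w,b)=\dim V(\lambda)_{\lambda_b}$. This is the Chen–Zhu conjecture, proved by Nie [Nie] and Zhou–Zhu [ZZ]. He–Zhou–Zhu [HZZ] proved that the stabilizers are very special parahoric subgroups.
* If $w$ has finite Coxeter part, then $N(w,b)\le1$ (He–Nie–Yu [HNY]).
* Schremmer [S1, S2] expressed $N(w,b)$ through the double Bruhat graph when $\operatorname{depth}(\lambda)$ is large compared with $\langle\lambda-\nu_b,\rho\rangle$. He determined nonemptiness and dimension for all $b$ when $\operatorname{depth}(\lambda)\ge2\operatorname{rk}G+14$, and conjectured the same answer for all shrunken $w$.
* For split $G$ and nonempty $X_w(b)$, Sadhukhan [Sa] proved $N(xt^\lambda,b)=\dim V_x(\lambda)_{\nu_b}$ when $\operatorname{depth}(\lambda)\ge3\langle\lambda-\nu_b,\rho\rangle$. Here $V_x(\lambda)$ is a Demazure module. He reduced general $w$ to elements of this form when $\operatorname{depth}(\lambda)$ is at least twice the Coxeter number.

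The hypothesis of Sadhukhan's counting formula ties $b$ to a small neighbourhood of $\lambda$. His formula is false without it (§6).

### 1.3 New results

For $x\in W$, let $R(x)\subset S$ be the smallest $\sigma$-stable set containing the support of $x$. Let $\mathrm{LS}_R(\lambda)$ be the set of Lakshmibai–Seshadri paths of shape $\lambda$ for the Levi subgroup of type $R$ of $\widehat G$ [Li]. A path $p$ has an initial direction $\iota(p)$ and a final direction $\phi(p)$, which we view as minimal coset representatives. Let $*$ be the Demazure product, and define
$$\mathcal B(x,\lambda)=\big\{p\in\mathrm{LS}_{R(x)}(\lambda):\ \iota(p)\le\sigma\big(\phi(p)*x^{-1}\big)\big\}.$$
For $\mu\in\Lambda$, let $\mathcal B(x,\lambda)_\mu$ be the subset where $\overline{p(1)}=\mu$.

**Theorem 1.** Let $w=xt^\lambda$ with $\lambda$ dominant, and let $b\in B(G)$ be arbitrary.

(a) If $w$ is shrunken, for example if $\lambda$ is regular, then
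$$N(w,b)=\#\mathcal B(x,\lambda)_{\lambda_b}.$$
Moreover, the stabilizer of each element of $\Sigma(w,b)$ is a very special parahoric subgroup of $J_b(F)$.

(b) Let $G$ be split, and assume that $w$ is shrunken or that $\operatorname{def}(b)=0$. Then $N(w,b)$ is the coefficient of $e^{\lambda_b}$ in
$$\sum_{u\in W_{R(x)}}u\big(e^\lambda\operatorname{ch}B_x(\infty)\big).$$
Here the character of the Demazure crystal $B_x(\infty)$ is a rational function, and the sum is a Laurent polynomial.

Let $H$ be the Hecke algebra of $\widetilde W$ over $\Bbbk=\mathbb C(v)$, with $T_s^2=QT_s+1$ and $Q=v-v^{-1}$. Let $\Theta(h)\in\Bbbk[\Lambda]$ be the trace of $h\sigma$ on the principal series $H\otimes_{\Bbbk[X]}\Bbbk[\Lambda]$.

For the next theorem, assume that $X$ contains elements $\omega_s^\vee$ dual to the simple roots. This holds for $GL_n$ and for adjoint groups. It is no restriction when computing $D$ and $N$: if $\kappa(w)=\kappa(b)$, they do not change on passing to $G_{\rm ad}$.

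Let $w=xt^\lambda y$ be shrunken, and put $\omega=\sum_{sy<y}\omega_s^\vee$. Then $xt^{\lambda-\omega}$ is shrunken, so it equals $aw_0$ with lengths adding. Expand
$$T_{\sigma^{-1}(t^\omega y)}\,T_a=\sum_{g\in\Gamma}c_g(Q)\,T_g,\qquad 0\neq c_g\in\mathbb N[Q].$$
There are at most $2^{\ell(t^\omega y)}$ terms, a bound independent of $\lambda$. Write $g=g'g''$ with $g'$ minimal in $gW$ and $g''\in W$. Set
$$g'w_0=x_gt^{\gamma_g},\qquad z_g=w_0g''w_0,\qquad \hat x_g=\sigma^{-1}(z_g)*x_g,\qquad D_g=\deg c_g+\ell(x_g)+\ell(z_g).$$
Let $n_g$ be the leading coefficient of $c_g$. Both $x_gt^{\gamma_g}$ and $\hat x_gt^{\gamma_g}$ are shrunken, with $\gamma_g$ dominant.

**Theorem 2.** Let $w$ be shrunken and $b$ arbitrary. Let $\Gamma_b$ be the set of $g\in\Gamma$ with $\bar\gamma_g-\lambda_b\in\sum_{s\in R(\hat x_g)}\mathbb N\bar\alpha_s^\vee$.

(a) $X_w(b)\ne\emptyset$ if and only if $\Gamma_b\neq\emptyset$. In that case $D(w,b)=\max_{g\in\Gamma_b}D_g$, and as $J_b(F)$-sets
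$$\Sigma(w,b)\cong\bigsqcup_{g\in\Gamma_b,\ D_g=D(w,b)}\Sigma(\hat x_gt^{\gamma_g},b)^{\sqcup n_g}.$$
Thus all stabilizers are very special, and $N(w,b)=\sum n_g\,\#\mathcal B(\hat x_g,\gamma_g)_{\lambda_b}$, summed over the same $g$.

(b) Assume that $\operatorname{dp}(w)\ge2$ or that $\operatorname{def}(b)=0$. The coefficient of $e^{\lambda_b}$ in $\Theta(T_w)$ vanishes if $X_w(b)=\emptyset$. Otherwise it is a polynomial in $Q$ with leading term $N(w,b)\,Q^{D(w,b)}$.

(c) Fix a reflection order. Consider the increasing labelled paths from $y^{-1}$ to $\sigma(x)$ in the double Bruhat graph whose weight has image $\bar\lambda-\lambda_b$ in $\Lambda$. Then $X_w(b)\neq\emptyset$ if and only if such a path exists, and $D(w,b)$ is the maximal length of such a path.

Part (c) is the nonemptiness and dimension formula in terms of $\lambda_b$ conjectured in the last section of [S2]. That conjecture also proposes an upper bound for $N$. We compute $N$ exactly, but do not compare it with that bound.

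Both theorems rest on Theorem 3 in §3. It is a non-recursive formula, with signs, that determines nonemptiness, $D(w,b)$ and $N(w,b)$ for **all** $w$ and $b$.

## 2. Preliminaries

For $J\subset S$, we use the standard notation $W_J$, $W^J$, ${}^JW$, $\Phi_J$, $\rho_J$ and $M_J$. The longest element of $W_J$ is $w_J$. Degrees and leading terms of elements of $\Bbbk$ are taken at $v=\infty$.

### 2.1 Newton points

For $\sigma$-stable $J$, let $\Lambda_J=\Lambda/\langle\bar\alpha_s^\vee:s\in J\rangle$. For $\xi\in\Lambda_J$, let $\xi^\natural\in X_{\mathbb Q}$ be the unique $\sigma$-fixed vector orthogonal to $\Phi_J$ with the same image as $\xi$ in $\Lambda_J\otimes\mathbb Q$. The projection $\kappa:\Lambda_J\to\Lambda_S$ has torsion-free kernel, so $\xi$ is determined by $\xi^\natural$ and $\kappa(\xi)$.

Since inverse Cartan matrices have nonnegative entries, we have:

**(2.1)** If $\sum c_s\alpha_s^\vee$ is $J$-dominant and $c_s\ge0$ for $s\notin J$, then all $c_s\ge 0$.

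Put $K_b=\{s:\langle\nu_b,\alpha_s\rangle=0\}$. By definition, $\lambda_b$ is the largest $\mu\in\Lambda$ with $\kappa(\mu)=\kappa(b)$ and $\mu^\natural\le\nu_b$. Let $O$ run over the $\sigma$-orbits in $S$. By [HV, §2] and [S0, Prop. 3.9],
$$\nu_b-\lambda_b^\natural=\sum_{O\subset K_b}c_O(\bar\alpha_O^\vee)^\natural\quad(0\le c_O<1),\qquad \operatorname{def}(b)=\langle\nu_b-\lambda_b^\natural,2\rho\rangle.\tag{2.2}$$

For dominant $\gamma$ and $\sigma$-stable $R$, put
$$B_R(\gamma)=\Big\{b\in B(G):\ \bar\gamma-\lambda_b\in\sum_{s\in R}\mathbb N\bar\alpha_s^\vee\Big\}.$$
By (2.2) and (2.1) with $J=K_b$, the condition is equivalent to $\kappa(b)=\kappa(\bar\gamma)$ together with $\bar\gamma^\natural-\nu_b\in\sum_{s\in R}\mathbb Q_{\ge0}\alpha_s^\vee$. By [HNY, Lemma 2.1] and its proof, $B(M_R,\gamma)\to B_R(\gamma)$ is a bijection that preserves Newton points. It therefore preserves $\lambda_b$ and the defect.

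### 2.2 Class polynomials

Let $\theta_\lambda$ be the Bernstein elements, with $\theta_\lambda=T_{t^\lambda}$ for dominant $\lambda$. For $u\in W$, put $\pi_u=Q^{-\ell(u)}T_u$. Then
$$\pi_s^2=\pi_s+Q^{-2},\qquad \theta_\lambda\pi_s=\pi_s\theta_{s\lambda}+\frac{\theta_\lambda-\theta_{s\lambda}}{1-\theta_{-\alpha_s^\vee}}.\tag{2.3}$$
The subalgebra $H_J$ generated by all $\theta_\lambda$ and the $T_s$ with $s\in J$ is the Hecke algebra of $M_J$. It has the characters
$$\operatorname{ind}_J:\ T_s\mapsto v,\ \ \theta_\lambda\mapsto v^{\langle\lambda,2\rho_J\rangle};\qquad \operatorname{St}_J:\ T_s\mapsto-v^{-1},\ \ \theta_\lambda\mapsto v^{-\langle\lambda,2\rho_J\rangle}.$$

Write $\equiv$ for congruence modulo the span of the elements $hh'-h'\sigma(h)$. For a $\sigma$-conjugacy class $\mathcal O\subset\widetilde W$, let $T_{\mathcal O}=T_z$ for some $z\in\mathcal O$ of minimal length. He and Nie proved that the $T_{\mathcal O}$ form a basis of $H$ modulo $\equiv$; see [He14, Thm. 2.2]. Define a linear form on this quotient by
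$$\tau_b(T_{\mathcal O})=\begin{cases}v^{-\langle\nu_b,2\rho\rangle}\operatorname{ind}_S(T_{\mathcal O})&\text{if $\mathcal O$ maps to $b$},\\0&\text{otherwise.}\end{cases}$$
Here $\operatorname{ind}_S(T_z)=v^{\ell(z)}$. By [He14, Thm. 6.1] and [HNY, §3.2], $\tau_b(T_w)=0$ if $X_w(b)=\emptyset$. Otherwise
$$\tau_b(T_w)=N(w,b)\,v^{D(w,b)-\operatorname{def}(b)}+\text{lower terms}.\tag{2.4}$$

### 2.3 Induced Steinberg modules

Let $J$ be $\sigma$-stable and let $\chi$ be a character of $\Lambda_J$. Put $I_{J,\chi}=H\otimes_{H_J}\operatorname{St}_J\chi$, where twisting by $\chi$ multiplies the value on $\theta_\lambda$ by $\chi(\lambda)$. Let $\sigma$ act by $\sigma\otimes1$. The basis $T_u\otimes 1$ ($u\in W^J$) gives a finite expansion
$$\operatorname{tr}(h\sigma\mid I_{J,\chi})=\sum_{\xi\in\Lambda_J}E_{J,\xi}(h)\,\chi(\xi).$$
The linear forms $E_{J,\xi}$ respect $\equiv$, and $\Theta(h)=\sum_\mu E_{\emptyset,\mu}(h)e^\mu$.

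Call a complex-valued $\chi$ *generic* if, as a character of $X$, its stabilizer in $W$ is $W_J$. Generic characters are Zariski dense: for any $\chi$, the character $\chi\cdot t^{\langle\cdot,2\rho-2\rho_J\rangle}$ is generic for almost all $t\in\mathbb C^\times$. Hence each $E_{J,\xi}(h)$ is a $\mathbb C$-linear combination of traces at generic characters.

Fix a generic $\chi$. The character $\psi(\lambda)=\chi(\lambda)v^{-\langle\lambda,2\rho_J\rangle}$ has trivial stabilizer in $W$. By (2.3), the $\theta_\lambda$ act triangularly with distinct diagonal characters. So there is a unique basis
$$m_u=\pi_u\otimes1+\text{shorter terms}\quad(u\in W^J),\qquad \theta_\lambda m_u=\psi(u^{-1}\lambda)\,m_u.$$
Uniqueness gives $\sigma m_u=m_{\sigma(u)}$. Moreover,
$$\pi_sm_u=a\,m_u+a'\,m_{su},\qquad a=\frac1{1-\psi(-u^{-1}\alpha_s^\vee)},\qquad a'=\begin{cases}0&su\notin W^J,\\1&u<su\in W^J,\\Q^{-2}+a(1-a)&su<u.\end{cases}\tag{2.5}$$
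Indeed, (2.3) shows that $(\pi_s-a)m_u$ has weight $su\psi$, which gives the first two cases. In the third case $m_u=(\pi_s-(1-a))m_{su}$, and the quadratic relation gives $a'$.

We record two consequences.

**(2.6) Mackey decomposition.** Let $L\subset S$ and $d\in{}^LW^J$, and put $A=L\cap dJd^{-1}$. The elements of $W^J\cap W_Ld$ are the products $zd$ with $z\in W_L\cap W^A$, and the lengths add. By (2.5), the corresponding vectors $m_{zd}$ span $H_Lm_d$, and $T_sm_d=-v^{-1}m_d$ for $s\in A$. Comparing dimensions gives
$$I_{J,\chi}=\bigoplus_dH_Lm_d,\qquad H_Lm_d\cong H_L\otimes_{H_A}\Bbbk m_d.$$

**(2.7) $\Theta(h)$ is $W^\sigma$-invariant.** For $J=\emptyset$, we have $a\in\mathbb C$, so $a'\neq0$ and every $m_u$ generates the module. Hence $1\otimes1\mapsto m_u$ defines an isomorphism $I_{\emptyset,u\chi}\cong I_{\emptyset,\chi}$ for $u\in W^\sigma$. It commutes with $\sigma$.

## 3. A closed formula for all class polynomials

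For $\sigma$-stable $J\subset K_b$, let
$$\Lambda_J(b)=\Big\{\xi\in\Lambda_J:\ \kappa(\xi)=\kappa(b),\ \ \xi^\natural-\nu_b\in\sum_{s\in K_b}\mathbb Q_{\ge0}\alpha_s^\vee\Big\}.$$

**Theorem 3.** For all $h\in H$ and $b\in B(G)$,
$$\tau_b(h)=\sum_{J=\sigma(J)\subset K_b}(-1)^{|J/\sigma|}\sum_{\xi\in\Lambda_J(b)}v^{-\langle\xi^\natural-\nu_b,2\rho\rangle}E_{J,\xi}(h).$$

The formula is modelled on Clozel's compact traces [Cl], which Kret [Kr] applied to Newton strata. Lemma 3.1 below is a weak form of He and Nie's Bernstein presentation of the cocenter [HN]. The complex in Step 3 is the one behind Kato's duality [Ka].

Let $\nu=\nu_b$ and $K=K_b$. Call $h\in H_K$ *$b$-pure* if the following two conditions hold.

* $h$ is homogeneous of degree $\kappa(b)$ for the $\Lambda_S$-grading of $H$.
* For some $n\ge1$ with $\sigma^n=1$ on $X$ and $n\nu\in X$, the element $h\sigma(h)\cdots\sigma^{n-1}(h)\,\theta_{-n\nu}$ is algebraic over $\Bbbk$.

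Note that $\theta_{n\nu}$ is central in $H_K$.

**Lemma 3.1.** If $\mathcal O$ maps to $b$, then $T_{\mathcal O}$ is congruent to a $b$-pure element.

*Proof.* By a theorem of He and Nie [He14, Thm. 2.3], $\mathcal O$ has a minimal length element $uz$ of the following form. The element $u$ lies in a finite standard parabolic subgroup $W'$ of the affine Weyl group. The element $z$ is $\sigma$-straight and minimal in $W'z$, it maps to $b$, and conjugation by $z\sigma$ permutes the simple reflections of $W'$.

Work in $H\rtimes\langle\sigma\rangle$. For sufficiently divisible $n$, put $Z=(T_z\sigma)^n$. By straightness, $Z=T_{t^{nd\nu}}$ for some $d\in W$. The element $Z$ centralizes the finite-dimensional Hecke algebra $H(W')$. So $Z$ commutes with $T_{uz}\sigma$, and $(T_{uz}\sigma)^nZ^{-1}\in H(W')$.

Since $\ell(dt^{n\nu})=\ell(d)+\ell(t^{n\nu})$, we have $Z=T_d\theta_{n\nu}T_d^{-1}$. Thus $h=T_d^{-1}T_{uz}T_{\sigma(d)}\equiv T_{\mathcal O}$ satisfies both conditions and commutes with $\theta_{n\nu}$.

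It remains to show that $h\in H_K$. Write $h=\sum_{y\in W}T_yf_y$ with $f_y\in\Bbbk[X]$. Suppose that $f_y\ne0$ for some $y\notin W_K$, and take such a $y$ of maximal length. The $T_y$-coefficient of $[\theta_{n\nu},h]$ is then $(\theta_{ny^{-1}\nu}-\theta_{n\nu})f_y\ne0$, a contradiction. ∎

**Lemma 3.2.** Let $h$ be $b$-pure, let $A\subset K$ be $\sigma$-stable, and let $\varphi$ be $\operatorname{St}_A$ or $\operatorname{ind}_A$. Write
$$\operatorname{tr}(h\sigma\mid H_K\otimes_{H_A}\varphi\chi)=\sum_{\zeta\in\Lambda_A}r_\zeta\,\chi(\zeta)\qquad(\chi:\Lambda_A\to\Bbbk^\times).$$
Then $r_\zeta=0$ unless $\kappa(\zeta)=\kappa(b)$ and $\zeta^\natural=\nu$.

*Proof.* The first condition follows from homogeneity. View $\nu$ in $\Lambda_A\otimes\mathbb Q$. Choose $f\in\operatorname{Hom}(\Lambda_A,\mathbb Z)$ that is integral at $\nu$ and injective on $\{\nu\}\cup\{\zeta^\natural:r_\zeta\ne0\}$.

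Take $\chi=t^f$ with $t\in\mathbb C^\times$. Then $\theta_{n\nu}$ acts by the scalar $t^{nf(\nu)}$. By purity, the eigenvalues of $t^{-f(\nu)}h\sigma$ lie in a finite set independent of $t$. So the Laurent polynomial $\sum r_\zeta t^{f(\zeta)-f(\nu)}$ takes finitely many values and is constant. ∎

At most one element of $\Lambda_A$ satisfies the two conditions of the lemma; we call it $\zeta_A$. For $\varphi=\operatorname{St}_A$, let $r_A(h)$ be its coefficient, and put $r_A(h)=0$ if $\zeta_A$ does not exist. Taking $A=K$ and $\varphi=\operatorname{ind}_K$ gives
$$\operatorname{ind}_S(h)=v^{\langle\nu,2\rho\rangle}\operatorname{ind}_K(h).\tag{3.1}$$

*Proof of Theorem 3.* Denote the right side by $\tau_b'(h)$. By Lemma 3.1 and (3.1), it suffices to prove that
$$\tau'_b(h)=\delta_{b,b'}\operatorname{ind}_{K_{b'}}(h)\qquad\text{for every $b'$-pure }h.\tag{3.2}$$
Write $\nu',K'$ for the data of $b'$. We may assume $\kappa(b)=\kappa(b')$, since otherwise both sides vanish.

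*Step 1: the traces.* Apply (2.6) with $L=K'$. Only the $\sigma$-fixed $d$ contribute to the trace. The algebra $H_A$ acts on $m_d$ by $\operatorname{St}_A\chi'$, where $\chi'(\lambda)=\chi(d^{-1}\lambda)v^{-\langle\lambda,2d\rho_J-2\rho_A\rangle}$. Lemma 3.2 gives
$$\operatorname{tr}(h\sigma\mid I_{J,\chi})=\sum_{d=\sigma(d)\in{}^{K'}W^J}r_A(h)\,v^{-\langle d^{-1}\nu',2\rho_J\rangle}\,\chi(d^{-1}\zeta_A),\qquad A=K'\cap dJd^{-1}.$$

The map $d\mapsto\mu=d^{-1}\nu'$ is a bijection from $({}^{K'}W)^\sigma$ to $(W\nu')^\sigma$. We have $d\in W^J$ exactly when $\mu$ is $J$-dominant. In that case
$$A=A(\mu,J):=d\,\{s\in J:\langle\mu,\alpha_s\rangle=0\}\,d^{-1}.$$
For $\xi=d^{-1}\zeta_A\in\Lambda_J$, the vector $\xi^\natural$ is the projection of $\mu$ along $\Phi_J^\vee$. Hence $\langle\xi^\natural,2\rho\rangle+\langle\mu,2\rho_J\rangle=\langle\mu,2\rho\rangle$. By (2.1), $\xi\in\Lambda_J(b)$ exactly when $\mu-\nu=\sum_{s\in K}c_s\alpha_s^\vee$ with $c_s\ge0$ for $s\notin J$. Therefore
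$$\tau'_b(h)=\sum_\mu v^{-\langle\mu-\nu,2\rho\rangle}\sum_J(-1)^{|J/\sigma|}\,r_{A(\mu,J)}(h).$$
Here $\mu$ runs over the elements of $(W\nu')^\sigma$ of the form $\nu+\sum_{s\in K}c_s\alpha_s^\vee$. The set $J$ runs over the $\sigma$-stable sets with
$$\{s\in K:c_s<0\}\subset J\subset\{s\in K:\langle\mu,\alpha_s\rangle\ge0\}.$$

*Step 2: cancellation.* Suppose $\mu\ne\nu$. For a $W$-invariant inner product,
$$0<(\mu-\nu,\mu-\nu)=\sum_{s\in K} c_s(\mu,\alpha_s^\vee).$$
So $c_s\langle\mu,\alpha_s\rangle>0$ for some $s\in K$. If both factors are negative, no $J$ is allowed. If both are positive, adding or removing the $\sigma$-orbit of $s$ is a sign-reversing involution on the allowed $J$, and it preserves $A(\mu,J)$.

Thus only $\mu=\nu$ contributes. This forces $b'=b$ and $d=1$, and leaves $\sum_{J\subset K}(-1)^{|J/\sigma|}r_J(h)$, summed over $\sigma$-stable $J$.

*Step 3: the remaining sum.* Consider the complex of $H_K$-modules
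$$C^k=\bigoplus_{J\subset K,\ |J|=k}(H_K\otimes_{H_J}\operatorname{St}_K)\otimes{\textstyle\bigwedge^k}\Bbbk^J.$$
Its differential is the sum over $s\in K\setminus J$ of the natural projection tensored with $s\wedge(\cdot)$. The operator $\sigma$ acts on the complex and permutes the summands.

For $\sigma$-stable $J$, it acts on $\bigwedge^{|J|}\Bbbk^J$ by $(-1)^{|J|-|J/\sigma|}$. By Lemma 3.2, the trace of $h\sigma$ on $H_K\otimes_{H_J}\operatorname{St}_K$ is $r_J(h)$. So the remaining sum is the alternating trace of $h\sigma$ on $C^\bullet$.

Filter $C^\bullet$ by the length of $u$ in the basis vectors $T_u\otimes1$. The graded complex is the direct sum, over $u\in W_K$, of the Koszul complexes of the sets $\{s\in K:us>u\}$. These are acyclic unless $u=w_K$. Hence the cohomology is a line in degree $0$, spanned by a vector $T_{w_K}\otimes1+\text{shorter terms}$.

On this line $\sigma$ acts by $1$, and $\theta_\lambda$ acts by $\operatorname{St}_K(\theta_{w_K\lambda})=v^{\langle\lambda,2\rho_K\rangle}$. Relation (2.3) then forces $T_s$ to act by $v$. The alternating trace is therefore $\operatorname{ind}_K(h)$, which proves (3.2). ∎

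## 4. The leading term

A *word* $h$ is a product of letters $\pi_s$ ($s\in S$) and $\theta_\lambda$ ($\lambda$ dominant). Its *support* $R$ is the union of the $\sigma$-orbits of the $s$ that occur. Its *weight* $\gamma$ is the sum of the $\lambda$ that occur. The word is *shrunken* if it contains consecutive letters forming $\pi_{w_L}\theta_\lambda$, where $L=\{s:\langle\lambda,\alpha_s\rangle=0\}$. If $xt^\lambda$ is shrunken, then $\pi_x\theta_\lambda$ can be written as a shrunken word.

The key estimate says that words of full support have small trace on the induced Steinberg modules.

**Lemma 4.1.** Let $h$ be a word with support $S$, and let $J\ne\emptyset$. Then $\deg E_{J,\xi}(h)<0$. If $h$ is shrunken, then $\deg E_{J,\xi}(h)<-\ell(w_J)$.

*Proof.* It suffices to bound the diagonal entries of $h\sigma$ in the basis $(m_u)$, for generic $\chi$. Put $\delta_u=u(2\rho_J)$. This is a nonempty sum of positive roots. A letter $\theta_\lambda$ multiplies $m_u$ by a scalar of degree $-\langle\lambda,\delta_u\rangle\le0$.

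In (2.5) we have $a=(1-cv^k)^{-1}$, where $c\in\mathbb C^\times$ and $k=\langle\alpha_s^\vee,\delta_u\rangle$. Hence:

* $a$ and $a'$ have degree at most $0$;
* $\deg a<0$ if $k>0$;
* $\deg a'<0$ if $su<u$ and $k\ne0$.

The diagonal entry at $u$ is a sum over walks in $W^J$ from $\sigma(u)$ to $u$. At each letter $\pi_s$, a walk either stays or is multiplied by $s$. We claim that in every such walk some letter $\pi_s$ contributes a factor of negative degree.

Suppose not. Then every stay has $k\le0$, and every downward move has $k=0$. Consider the function
$$z\mapsto\#\{\beta>0:\ z\beta<0,\ \langle\beta^\vee,\rho_J\rangle\ne0\}.$$
It takes the same value at $\sigma(u)$ and at $u$. It is unchanged by moves with $k=0$, and it increases under upward moves with $k\ne0$. So every move has $k=0$, and $\delta$ is constant along the walk.

It follows that $\delta_u$ is $\sigma$-fixed and that $\langle\alpha_s^\vee,\delta_u\rangle\le0$ for every $s$ in the word. This inequality then holds for all $s\in S$. A nonempty sum of positive roots cannot be antidominant. This proves the claim and the first bound.

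Now let $h$ be shrunken. After a twisted cyclic rotation, we may assume $h=h'\pi_{w_L}\theta_\lambda$. Write $\sigma(u)=zd$ as in (2.6), with $A=L\cap dJd^{-1}$. Exactly $\ell(w_A)$ roots of $\sigma(u)\Phi_J^+$ are orthogonal to $\lambda$. So the last letter $\theta_\lambda$ contributes degree at most $\ell(w_A)-\ell(w_J)$. If $A=\emptyset$, the claim gives the required strict bound.

Suppose $A\ne\emptyset$. By (2.5), $m_{zd}$ is a combination of the vectors $\pi_ym_d$ ($y\in W_L$) with coefficients of degree at most $0$. The braid relations give
$$\pi_{w_L}\pi_ym_d=\pi_{w_Lyw_L}\,\pi_{w_Lw_A}\,\pi_{w_A}m_d,\qquad \pi_{w_A}m_d=(1-v^2)^{-\ell(w_A)}m_d.$$
So all coordinates of $\pi_{w_L}m_{zd}$ have degree at most $-2\ell(w_A)$. The diagonal entry therefore has degree at most $-\ell(w_J)-\ell(w_A)<-\ell(w_J)$. ∎

For a word $h$ with support $R$ and weight $\gamma$, let $\Theta^R(h)$ be the principal series trace computed in $H_R$. By (2.3), it lies in $\mathbb Z[Q^{-2}][\Lambda]$. Also by (2.3):

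**(4.1)** The exponents of $\Theta^R(h)$ are images of elements of $(\gamma+\mathbb Z\Phi_R^\vee)\cap\operatorname{conv}(W_R\gamma)$.

Let $\Xi(h)\in\mathbb Z[\Lambda]$ be the value of $\Theta^R(h)$ at $Q^{-2}=0$.

At $Q^{-2}=0$, the relations (2.3) are those of the Demazure operators. In that algebra, the Pittie–Ram formula [PR] (see also [GR]) states that
$$\theta_\lambda\pi_{u^{-1}}=\sum_{p\in\mathrm{LS}_R(\lambda),\ \iota(p)\le u}\pi_{\phi(p,u)^{-1}}\,\theta_{p(1)}\qquad(u\in W_R).\tag{4.2}$$
To define $\phi(p,u)$, start from $u$ and lift the successive directions of $p$ to $W_R$, each time taking the largest lift below the previous element. The last lift is $\phi(p,u)$. It lies in the coset of $\phi(p)$, and it is order-preserving in $u$.

**Lemma 4.2.** If $b\in B_R(\gamma)$, then the coefficient $[e^{\lambda_b}]\,\Xi(h)$ is positive.

*Proof.* We may assume $R=S$. Use the basis $\pi_{u^{-1}}\otimes1$, on which $\pi_s$ acts by $u\mapsto u*s$. Choose a path for each letter $\theta_\lambda$. By (4.2), the corresponding part of $h\sigma$ is given by an order-preserving map $f$ from an upper set of $W$ to $W$. The coefficient $[e^\mu]\Xi(h)$ counts the pairs consisting of a choice of paths of total weight $\mu$ and a fixed point of $f$.

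Deleting letters $\pi_s$ replaces $f$ by a map $f'\le f$, whose domain is contained in that of $f$. If $f'(u)=u$, the sequence $u\le f(u)\le f^2(u)\le\cdots$ ends at a fixed point of $f$. So we may assume that $h$ has exactly one letter $\pi_s$ from each $\sigma$-orbit.

Now use (2.5) with $J=\emptyset$. A walk from $\sigma(u)$ to $u$ gives $c\sigma=u\sigma u^{-1}$, where $c$ is the product of the reflections at which the walk moves. We show that $c=1$.

If $c\sigma$ fixes $\eta\in X_{\mathbb Q}$, then $\sigma\eta-\eta$ is a combination of simple coroots from distinct orbits. Its $\sigma$-average is zero, so it is zero. Thus the fixed space of $c\sigma$ lies in that of $\sigma$. The two operators are conjugate, so these spaces are equal. Hence $c$ fixes $\rho^\vee$, and $c=1$.

Only the constant walks remain, so
$$\Xi(h)=\sum_{u\in W^\sigma}u\Big(e^{\bar\gamma}\prod_{O}\big(1-e^{-\bar\alpha_O^\vee}\big)^{-1}\Big).$$
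Expand every term as a series in negative coroots. A term with $u\ne1$ contains only exponents $u\mu$ with $\mu\not\le\bar\gamma$.

Since $b\in B(G,\gamma)$, the variety $X_\gamma(b)$ in the affine Grassmannian is nonempty [Ga]. So $\lambda_b$ is the image of a weight of $V(\gamma)$ [Nie, ZZ]. Hence $u^{-1}\lambda_b\le\bar\gamma$ for all $u\in W^\sigma$. Only $u=1$ contributes, and the coefficient for this word is $1$. ∎

**Proposition 4.3.** Let $h$ be a word with support $R$ and weight $\gamma$.

(i) If $b\notin B_R(\gamma)$, then $\tau_b(h)=0$ and $[e^{\lambda_b}]\Theta^R(h)=0$.

(ii) Let $b\in B_R(\gamma)$, and assume that $h$ is shrunken or that $\operatorname{def}(b)=0$. Then $\tau_b(h)$ has the positive leading term $\big([e^{\lambda_b}]\Xi(h)\big)\,v^{-\operatorname{def}(b)}$.

*Proof.* *Reduction to $R=S$.* Apply Mazur's inequality and Lemma 3.1 to $M_R$. They show that $h$ is congruent in $H_R$ to a linear combination of elements $h'$, each of which is $b'$-pure for $M_R$ for some $b'\in B(M_R,\gamma)$.

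The Newton point $\nu'$ of $b'$ is $G$-dominant. So $h'$ is also pure for $G$, with respect to the image of $b'$. Lemma 3.2 for $M_R$ gives
$$v^{-\langle\nu',2\rho\rangle}\operatorname{ind}_S(h')=v^{-\langle\nu',2\rho_R\rangle}\operatorname{ind}_R(h').$$
By (3.1) and (3.2), $\tau_b(h)$ vanishes for $b\notin B_R(\gamma)$. For $b\in B_R(\gamma)$, it equals the same quantity computed in $M_R$. Together with (4.1), this proves (i) and reduces (ii) to the case $R=S$.

We now apply Theorem 3, with $\nu=\nu_b$ and $K=K_b$.

*The terms with $J=\emptyset$.* If $\mu\in\Lambda_\emptyset(b)$, then $w_K\mu^\natural\le\nu$, so $w_K\mu\le\lambda_b$. By (2.2),
$$\langle\mu^\natural-\nu,2\rho\rangle=\langle\nu-w_K\mu^\natural,2\rho\rangle\ge\operatorname{def}(b).\tag{4.3}$$
Equality holds exactly for $\mu=w_K\lambda_b$, which does lie in $\Lambda_\emptyset(b)$. By (2.7), these terms sum to $\big([e^{\lambda_b}]\Xi(h)\big)v^{-\operatorname{def}(b)}$ plus lower terms. The coefficient is positive by Lemma 4.2.

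*The terms with $J\ne\emptyset$.* If $\operatorname{def}(b)=0$, these terms have negative degree by the first bound in Lemma 4.1.

Suppose instead that $h$ is shrunken. Lift $\xi\in\Lambda_J(b)$ to $\mu\in X$ with $\langle\mu,\beta\rangle\in\{0,1\}$ for all $\beta\in\Phi_J^+$. By (2.1), $\bar\mu\in\Lambda_\emptyset(b)$. So (4.3) gives
$$\langle\xi^\natural-\nu,2\rho\rangle=\langle\mu-\nu,2\rho\rangle-\langle\mu,2\rho_J\rangle\ge\operatorname{def}(b)-\ell(w_J).$$
By the second bound in Lemma 4.1, the term indexed by $(J,\xi)$ has degree less than $-\operatorname{def}(b)$. ∎

## 5. Proofs of Theorems 1 and 2

### 5.1 From identities to components

Consider three moves on products of standard basis elements of $H$:

1. split or merge factors whose lengths add;
2. move a factor from one end to the other, twisting it by $\sigma^{\pm1}$;
3. replace $T_sT_s$ by $QT_s+1$.

Attach to $T_{w_1}\cdots T_{w_r}$ the variety of chains of flags $g_0,\dots,g_r=b\sigma(g_0)$ with successive relative positions $w_i$. Moves 1 and 2 induce $J_b(F)$-equivariant universal homeomorphisms. Move 3 decomposes the variety into a $\mathbb G_m$-bundle and an $\mathbb A^1$-bundle. This is the Deligne–Lusztig reduction of Görtz–He [GH, §2]; see also [Sa, §4.1].

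Suppose that these moves turn $T_w$ into a sum of monomials $Q^nT_{w'}$. Then $X_w(b)$ has one locally closed piece for each monomial. Up to universal homeomorphisms, the piece is an iterated bundle over $X_{w'}(b)$ of relative dimension $\frac12(\ell(w)-\ell(w')+n)$. Hence:

**(5.1)** For the monomials with $n+D(w',b)=D(w,b)$, the sets $\Sigma(w',b)$ embed equivariantly and disjointly in $\Sigma(w,b)$.

### 5.2 Proof of Theorem 1

We have $T_w=Q^{\ell(x)}\pi_x\theta_\lambda$. Under the hypotheses of either part, Proposition 4.3 and (2.4) give
$$N(w,b)=[e^{\lambda_b}]\,\Xi(\pi_x\theta_\lambda).$$
They also give $D(w,b)=\ell(x)$ whenever $X_w(b)\ne\emptyset$.

(a) By (4.2), at $Q^{-2}=0$ we have
$$\pi_x\theta_\lambda\sigma(\pi_{u^{-1}}\otimes1)=\sum_{\iota(p)\le\sigma(u)}\pi_{(\phi(p,\sigma u)*x^{-1})^{-1}}\otimes e^{\overline{p(1)}}.$$
Every simple reflection fixing $\lambda$ is a left descent of $x^{-1}$. So $\phi(p,\sigma u)*x^{-1}=\phi(p)*x^{-1}$. A path $p$ therefore contributes to the trace only at $u=\phi(p)*x^{-1}$, and it does so exactly when $p\in\mathcal B(x,\lambda)$. This proves the formula.

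For the stabilizers, assume $X_w(b)\neq\emptyset$ and put $z=w_0x^{-1}$. Then $T_{w_0t^\lambda}=T_zT_w\equiv T_wT_{\sigma(z)}$. Since $ws<w$ for all $s\in S$, the expansion of this product contains the monomial $Q^{\ell(z)}T_w$. Also
$$\ell(z)+D(w,b)=\ell(w_0)=D(w_0t^\lambda,b).$$
By (5.1), $\Sigma(w,b)$ embeds equivariantly in $\Sigma(w_0t^\lambda,b)$. The stabilizers in the latter set are very special by [HZZ, Thm. A and Prop. 2.4.10].

(b) We may assume $R(x)=S$. Let $C_x$ be the diagonal entry of $\pi_x$ at $m_1$ for $J=\emptyset$, evaluated at $Q^{-2}=0$. By (2.5), it is a polynomial in the functions $(1-e^{\beta^\vee})^{-1}$, and it does not depend on $\lambda$. The isomorphisms in (2.7) give
$$\Xi(\pi_x\theta_\lambda)=\sum_{u\in W}u(e^\lambda C_x).$$

To identify $C_x$, expand in negative coroots, fix $\delta$, and take $\operatorname{depth}(\lambda)$ large. Only $u=1$ contributes to the coefficient of $e^{\lambda-\delta}$. Since $p(1)\le\phi(p)\lambda$, every path of weight $\lambda-\delta$ has $\phi(p)=1$.

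The computation in (a) now shows that $[e^{-\delta}]C_x$ counts the paths of this weight with $\iota(p)\le x^{-1}$. The paths with $\iota(p)\le x^{-1}$ form the Demazure crystal $B_{x^{-1}}(\lambda)$ [Li]. Hence $C_x=\operatorname{ch}B_{x^{-1}}(\infty)$. Kashiwara's weight-preserving involution exchanges $B_{x^{-1}}(\infty)$ and $B_x(\infty)$ [Ks], so $C_x=\operatorname{ch}B_x(\infty)$. ∎

### 5.3 Proof of Theorem 2

We rotate the factor $t^\omega y$, as in [He21] and [Sa]. We keep the factor $T_{w_0}$ intact, which removes the need for a depth hypothesis.

For dominant $\eta$, put $w_\eta=xt^{\lambda+\eta}y$. Then $T_{w_\eta}=T_aT_{w_0}\theta_\eta T_{t^\omega y}$. The braid relations give $T_gT_{w_0}=T_{g'w_0}T_{z_g}$. Hence
$$T_{w_\eta}\equiv\sum_{g\in\Gamma}c_g(Q)\,Q^{\ell(x_g)+\ell(z_g)}\,h_{g,\eta},\qquad h_{g,\eta}=\pi_{x_g}\theta_{\gamma_g}\pi_{z_g}\theta_\eta.\tag{5.2}$$
Each $h_{g,\eta}$ is a shrunken word with support $R(\hat x_g)$ and weight $\gamma_g+\eta$. By Proposition 4.3, $\tau_b$ sends each summand either to zero or to an element with positive leading coefficient. So leading terms do not cancel.

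(a) Take $\eta=0$. The statements on nonemptiness and on $D(w,b)$ follow from Proposition 4.3 and (2.4). Rotating $\pi_{z_g}$ shows that $\Xi(h_{g,0})=\Xi(\pi_{\hat x_g}\theta_{\gamma_g})$. This gives the formula for $N(w,b)$.

The expansion of $T_{\sigma^{-1}(z_g)}T_{x_g}$ contains the monomial $Q^{\ell(z_g)+\ell(x_g)-\ell(\hat x_g)}T_{\hat x_g}$. So the moves of §5.1 produce $n_g$ monomials $Q^{D_g-\ell(\hat x_g)}T_{\hat x_gt^{\gamma_g}}$ for each $g$. By (5.1), the disjoint union in the theorem embeds equivariantly in $\Sigma(w,b)$. Both sets have the same finite number of orbits, so the embedding is a bijection.

(b) If $\operatorname{def}(b)=0$, put $k=1$ and use (5.2) with $\eta=0$. Otherwise $\operatorname{dp}(w)\ge2$. In that case put $k=2$ and $\eta=\sum_s\omega_s^\vee$, and apply (5.2) to the shrunken element $xt^{\lambda-\eta}y$.

In both cases, $T_w$ is congruent to an $\mathbb N[Q]$-combination of shrunken words $h$ whose support $R$ and weight $\gamma$ satisfy $\langle\gamma,\alpha_s\rangle\ge k$ for $s\notin R$. By (2.2), we also have $\langle\lambda_b^\natural,\alpha_s\rangle>-k$ for all $s\in S$.

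By (2.6),
$$[e^{\lambda_b}]\,\Theta(h)=\sum_{d\in({}^RW)^\sigma}[e^{d\lambda_b}]\,\Theta^R(h).$$
If $d\ne1$, choose $s$ such that $\beta=-d\alpha_s$ is positive. Then $\beta\notin\Phi_R$ and $\langle d\lambda_b^\natural,\beta\rangle<k$. By (4.1), every exponent $\mu$ of $\Theta^R(h)$ satisfies $\langle\mu^\natural,\beta\rangle\ge k$. So only $d=1$ contributes.

By Proposition 4.3, $[e^{\lambda_b}]\Theta(h)$ and $v^{\operatorname{def}(b)}\tau_b(h)$ either both vanish or have the same positive leading term. Summing over the words and applying (2.4) proves (b).

(c) Lift $\lambda_b$ to $\mu\in X$. Choose a dominant $\eta$ such that $\mu+\eta$ is dominant and $\operatorname{depth}(\lambda+\eta)\ge2\operatorname{rk}G+14$. Let $b_\eta=[t^{\mu+\eta}]$, so that $\lambda_{b_\eta}=\lambda_b+\bar\eta$.

By definition, $b_\eta\in B_R(\gamma_g+\eta)$ if and only if $b\in B_R(\gamma_g)$. By (5.2) and Proposition 4.3, $X_w(b)$ is nonempty exactly when $X_{w_\eta}(b_\eta)$ is, and then
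$$D(w,b)=D(w_\eta,b_\eta).$$
The two pairs define the same set of paths in the double Bruhat graph. For the pair $(w_\eta,b_\eta)$, the assertion is [S2, Thm. 1.3]. ∎

## 6. Special cases and sharpness

**Known cases.** For $x=w_0$, the inequality defining $\mathcal B(x,\lambda)$ always holds, and Theorem 1(a) is the Chen–Zhu formula. For a $\sigma$-Coxeter element $x$, the computation in Lemma 4.2 gives multiplicity one, in agreement with [HNY].

Let $G$ be split and $\lambda$ regular, and suppose that $\lambda_b\not\le s\lambda$ for all $s\in S$. Then every path of weight $\lambda_b$ has $\phi(p)=1$. By Theorem 1(b), the count is symmetric under $x\mapsto x^{-1}$. Theorem 1(a) therefore gives $N(xt^\lambda,b)=\dim V_x(\lambda)_{\lambda_b}$, which is Sadhukhan's formula.

**The Demazure formula does not extend.** Take $G=GL_3$, $x=s_1s_2$, $\lambda=(5,1,0)$ and $b=t^{(2,2,2)}$. Then $N(xt^\lambda,b)=1$. Every weight of $V_x(\lambda)$ has third coordinate at most $1$, so $V_x(\lambda)_{\nu_b}=0$.

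**Theorem 1(a) needs the shrunken hypothesis.** Take $G=GL_4$, $\lambda=(1,1,0,0)$ and $x=s_2s_1s_3s_2$. Let $b$ be basic of slope $\frac12$, so that $\lambda_b=(0,1,0,1)$ and $\operatorname{def}(b)=2$.

The element $t^\lambda x$ has length zero, so $\tau_b(T_x^{-1}\theta_\lambda)=1$. For $z\in W$, the element $zt^\lambda$ is cordial [He21, Thm. 4.2], so $D(zt^\lambda,b)=\ell(z)$ whenever the variety is nonempty [MV]. Expanding $T_x^{-1}$ and comparing coefficients of $v^2$ gives
$$\sum_{z\le x}(-1)^{\ell(z)}N(zt^\lambda,b)=0.$$
By Proposition 4.3(i), only the $z$ of full support contribute. These are $x$, $s_2s_1s_3$ and $s_1s_3s_2$. The element $s_2s_1s_3t^\lambda$ is shrunken and has $N=1$, and $s_1s_3s_2t^\lambda$ is a cyclic shift of it. Hence
$$N(xt^\lambda,b)=2>1=\dim V(\lambda)_{\lambda_b}.$$
So no set of paths of shape $\lambda$ and weight $\lambda_b$ can count these orbits.

**Theorem 2(b) needs its hypothesis.** Take $G=GL_2$, $w=t^{(1,0)}$ and $b$ basic of slope $\frac12$. Then $\operatorname{dp}(w)=1$ and $X_w(b)=\emptyset$, but $[e^{\lambda_b}]\Theta(T_w)=1$.
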